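\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Uniqueness and attraction of self-similar solutions with fat tails for Smoluchowski's coagulation equation with product kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the scaling hypothesis for fat-tailed solutions of Smoluchowski's coagulation equation with the product kernel $K(x,y)=2(xy)^{\gamma/2}$, for every homogeneity $\gamma\in(0,1)$ and every tail exponent $\gamma<\rho<\max\{\frac{1+\gamma}{2},1-\frac{\gamma}{4}\}$. The self-similar profile is unique up to rescaling, and it attracts every solution whose initial tail is regularly varying with index $-\rho$. Neither the kernel nor the data are subject to a smallness condition. Larger tail exponents and the case of finite mass are not covered.

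The main step is uniqueness of the solution that starts from a pure power law. It follows from two Lyapunov functionals for the Laplace transform: a cubic relative entropy, which works up to the Kolmogorov--Zakharov exponent $\frac{1+\gamma}{2}$, and a weighted $L^2$ distance, which does not increase along pairs of solutions if $\gamma\le\frac23$.
\end{abstract}

\section{Introduction}

\subsection{Smoluchowski's equation and the scaling hypothesis}

In Smoluchowski's model of coagulation, clusters of sizes $x$ and $y$ merge at rate $K(x,y)$, and the size distribution $f$ obeys
\begin{equation}\label{smolu}
\partial_t f(t,x)=\frac12\int_0^x K(x-y,y)f(t,x-y)f(t,y)\,\dd y-f(t,x)\int_0^\infty K(x,y)f(t,y)\,\dd y .
\end{equation}
If $K$ is homogeneous of degree $\gamma<1$, the equation is invariant under
\begin{equation}\label{scaling}
f(t,x)\longmapsto TR^{1+\gamma}f(Tt,Rx),\qquad T,R>0 ,
\end{equation}
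and one can look for self-similar solutions
\begin{equation}\label{ss}
f(t,x)=t^{-1-(1+\gamma)\beta}g\big(xt^{-\beta}\big),\qquad \beta=\frac1{\rho-\gamma}.
\end{equation}
The value $\rho=1$ corresponds to finite mass, and $\rho<1$ to a fat tail $g(x)\sim Cx^{-1-\rho}$. The scaling hypothesis asserts that the profile $g$ is unique up to rescaling and describes the long-time behaviour of all solutions with the same kind of tail. Menon and Pego \cite{MP04} proved this for the solvable kernels $2$, $x+y$ and $xy$.

For other kernels the existence of profiles is well understood. Profiles with finite mass were obtained in \cite{EMR05,FL05}. Fat-tailed profiles were constructed by Niethammer and Vel\'azquez \cite{NV13} for kernels bounded by $C(x^\gamma+y^\gamma)$ and all $\rho\in(\gamma,1)$, and by Niethammer, Throm and Vel\'azquez \cite{NTV} for singular kernels. These constructions use compactness and give no information on uniqueness or stability. In \cite{NTV} uniqueness is singled out as a main open problem.

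The published results on these two questions are much more restricted. For small perturbations of the constant kernel, uniqueness is known for finite mass \cite{NTV15} and for fat tails \cite{Throm}. For small bounded perturbations, convergence of solutions with finite mass is known as well \cite{CT}. Lauren\c{c}ot \cite{Lau} proved uniqueness of the finite-mass profile for $2(xy)^{-\alpha}$. For the diagonal kernel, which has a maximum principle, solutions with finite mass are in general asymptotically periodic rather than self-similar \cite{LNV}.

In this paper we prove uniqueness and global attraction of fat-tailed profiles for the product kernel, at every homogeneity $\gamma\in(0,1)$. This kernel is not solvable, and formal and numerical studies indicate that its profiles oscillate \cite{MNV,HNV}. Our proof does not rely on a comparison principle or on closeness to a solvable case.

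\subsection{Assumptions on the kernel and main result}

Throughout the paper
\begin{equation*}
K_0(x,y)=2(xy)^a,\qquad \gamma=2a\in(0,1).
\end{equation*}
In the convergence statement we allow any symmetric measurable kernel with
\begin{equation}\label{AssK}
0\le K\le CK_0,\qquad \frac{K(x,y)}{K_0(x,y)}\to1\quad\text{as }\min\{x,y\}\to\infty .
\end{equation}
Solutions are measures, so that the discrete equation is included, and \eqref{scaling}, \eqref{ss} are understood accordingly.

\begin{definition}\label{Def:sol}
A solution of \eqref{smolu} is a measurable family $(f(t))_{t\ge0}$ of non-negative measures on $(0,\infty)$ such that
\[
\phi(t,s):=\int(1-\ee^{-sx})\,f(t,\dd x)
\]
is finite and satisfies, for all $t\ge0$ and $s>0$,
\begin{equation}\label{weak}
\phi(t,s)=\phi(0,s)-\frac12\int_0^t\iint K(x,y)(1-\ee^{-sx})(1-\ee^{-sy})\,f(\tau,\dd x)f(\tau,\dd y)\,\dd\tau .
\end{equation}
\end{definition}

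This is the usual weak formulation with the test functions $1-\ee^{-sx}$. It allows infinitely many small clusters, but no influx of mass from size zero.

\begin{theorem}\label{T.main}
Let $\gamma\in(0,1)$ and
\begin{equation}\label{range}
\gamma<\rho<\rho_*(\gamma):=\max\Big\{\frac{1+\gamma}2,\;1-\frac\gamma4\Big\}.
\end{equation}
\begin{enumerate}[(i)]
\item For $K=K_0$ there is exactly one solution with initial datum $\frac{\rho}{\Gamma(1-\rho)}x^{-1-\rho}\,\dd x$. It has the form \eqref{ss}, and its profile $g_\rho$ satisfies $g_\rho([x,\infty))\sim x^{-\rho}/\Gamma(1-\rho)$ as $x\to\infty$.
\item Let $g\neq0$ be a non-negative measure such that \eqref{ss} is a solution for $K_0$ on every interval $[t_0,\infty)$ with $t_0>0$, and
\begin{equation}\label{upper}
\int_{(0,r]}x\,g(\dd x)\le Cr^{1-\rho}\qquad\text{for all }r>0 .
\end{equation}
Then $g=R^{1+\gamma}g_\rho(R\,\cdot)$ for some $R>0$.
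\item Let $K$ satisfy \eqref{AssK}, and let $f$ be any solution for which $F(x)=f(0,[x,\infty))$ is regularly varying at infinity with index $-\rho$. Choose $\sigma(t)\to\infty$ such that $\Gamma(1-\rho)\,t\,\sigma(t)^\gamma F(\sigma(t))\to1$. Then
\[
\lim_{t\to\infty}\;t\,\sigma(t)^\gamma\int\psi\Big(\frac x{\sigma(t)}\Big)f(t,\dd x)=\int\psi(x)\,g_\rho(\dd x)
\]
for every continuous $\psi$ on $(0,\infty)$ with $|\psi(x)|\le\min\{1,x\}$.
\end{enumerate}
\end{theorem}

The bound \eqref{upper} is the one that comes with the existence results in \cite{NV13,NTV}. For data close to the power law at infinity we also obtain algebraic rates (Remark~\ref{Rem:rates}).

\begin{remark}
For every $\gamma$ the range \eqref{range} contains at least half of the interval $(\gamma,1)$, and it contains all admissible exponents below $\frac56$. It falls short of the full scaling hypothesis: we prove nothing about convergence for $\rho_*(\gamma)\le\rho\le1$, and in particular nothing for finite mass.
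\end{remark}

\subsection{Strategy of the proof}

Let $K=K_0$ and set
\[
u(t,s):=\int x^a(1-\ee^{-sx})\,f(t,\dd x).
\]
With $c=a/\Gamma(1-a)$ we have $x^a=c\int_0^\infty(1-\ee^{-rx})r^{-1-a}\,\dd r$. Hence \eqref{weak} becomes the closed equation
\begin{equation}\label{eq:phi}
\partial_t\phi=-u^2,\qquad u=\D\phi,\qquad 
\D h(s):=c\int_0^\infty\frac{h(s)+h(r)-h(s+r)}{r^{1+a}}\,\dd r .
\end{equation}
The linear operator $\D$ acts on powers by $\D s^z=\mu(z)s^{z-a}$, where
\begin{equation}\label{symbol}
\mu(z)=\frac{z(1-z)}{z-a}\,\frac{\Gamma(1+a-z)}{\Gamma(2-z)} .
\end{equation}
Representations by fractional derivatives have been used before in \cite{CM}, and for the Laplace transform of the product kernel in \cite{BF}.

The datum in Theorem~\ref{T.main}(i) corresponds to $\phi(0,s)=s^\rho$. Once we know that it has only one solution, the rest follows from compactness and scale invariance (Section~\ref{sec:limit}), as in Kamin's work on the porous medium equation \cite{Kamin}. The difficulty lies in the uniqueness. The datum has an infinite moment of order $\gamma$, so the well-posedness theory of \cite{FL06} does not apply.

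In Section~\ref{sec:entropy} we treat $\rho<\frac{1+\gamma}2$. Applying $\D$ to \eqref{eq:phi} gives $\partial_tu=-\D(u^2)$. We regard this as a non-local Burgers equation and use the relative entropy method of Dafermos and DiPerna \cite{Daf,DiP} with the entropy $u^3/3$. Two facts make this possible. The operator $\D$ is positive in suitable weighted $L^2$ spaces, and there is a comparison function that decreases in time. The exponent $\frac{1+\gamma}{2}$ is that of the Kolmogorov--Zakharov constant flux solution \cite{CRZ}. It appears here because $\mu$ changes sign at $z=1$.

In Section~\ref{sec:contraction} we treat $\gamma\le\frac23$ and $\rho<1-\frac\gamma4$. We show that $\D$ stays positive when the weight is multiplied by an arbitrary concave increasing function. This gives a contraction between any two solutions with suitable data. Weighted norms of Laplace transforms were used for solvable and nearly constant kernels in \cite{CLT,NTV15,Throm}, and Lyapunov functionals for the constant kernel were found in \cite{LM}.

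Elementary properties of $\D$ are collected in the appendix. For locally Lipschitz $h$ on $(0,\infty)$ we write
\[
\norm h_\alpha:=\operatorname*{ess\,sup}_{s>0}\;s^{-\alpha}\big(|h(s)|+s|h'(s)|\big).
\]
Since $z^k\ee^{-z}\le k!\,(1-\ee^{-z})$ for $z\geq 0$ and $k\geq1$, we have $s^k|\partial_s^k\phi|\le k!\,\phi$, and the same holds for $u$. Moreover $\phi$ is non-increasing in $t$. By Lemma~\ref{Lem:D}, a bound $\phi(0,s)\le Ms^\rho$ therefore implies
\begin{equation}\label{apriori}
s^k|\partial_s^k\phi(t,s)|\le k!\,Ms^\rho\quad(k\geq0),\qquad \norm{u(t)}_{\rho-a}\le C\qquad\text{for all }t\ge0 .
\end{equation}
We will use the abbreviations
\[
\nu:=\rho-\gamma,\qquad q:=2\rho-\gamma=\gamma+2\nu,\qquad u_0(s):=\D s^\rho=\mu(\rho)s^{\rho-a}.
\]

\section{A relative entropy below the Kolmogorov--Zakharov exponent}\label{sec:entropy}

In this section $K=K_0$ and $\gamma<\rho<\frac{1+\gamma}2$, so that $\gamma<q<1$. We fix
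\begin{equation}\label{pchoice}
q<p<\min\Big\{1,\;q+\frac\nu2\Big\},
\end{equation}
and for $u,v\ge0$ we put
\[
\eta(u|v):=\frac{u^3}3-uv^2+\frac{2v^3}3=\frac13(u-v)^2(u+2v).
\]

\begin{proposition}\label{P.entropy}
There is a continuous function $v\ge0$ on $[0,\infty)\times(0,\infty)$, with $v(0,\cdot)=u_0$, that has the following property. If a solution satisfies
\[
\phi(0,s)\le Ms^\rho,\qquad |u(0,s)-u_0(s)|\le Ms^{q-a}\qquad\text{for all }s>0,
\]
then
\[
E(t):=\int_0^\infty\eta\big(u(t,s)\,|\,v(t,s)\big)\,s^{a-1-2p}\,\dd s
\]
is finite and non-increasing.
\end{proposition}

\subsection{Construction of a decreasing comparison function}

We do not need to know that $v$ is the transform of a measure. It is enough to solve a truncated equation.

\begin{lemma}\label{Lem:v}
There is $Y\in C^1([0,\infty))$ with $Y(0)=1$ and $-C(1+\theta)^{-2}\le Y'(\theta)\le0$ such that
\[
V(t,s):=u_0(s)\,Y\big(\mu(\rho)\,t\,s^\nu\big),\qquad v:=V_+
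\]
satisfy $\partial_tV=-\D(v^2)$.
\end{lemma}

\begin{proof}
By homogeneity the equation is equivalent to
\[
Y'(\theta)=-\D\big[r\mapsto r^qY_+(\theta r^\nu)^2\big](1).
\]
Let $b:=\mu(q)$, which is positive because $a<q<1$. For $L\ge1$ let $\Y$ be the set of non-increasing Lipschitz functions $y\colon[0,\infty)\to[0,1]$ with
\[
y(\theta)\le(1+b\theta)^{-1},\qquad |y'(\theta)|\le L(1+\theta)^{-2}.
\]
This set is non-empty, convex and compact in the supremum norm. For $y\in\Y$, formula \eqref{kernelform} with $\alpha=q$ gives
\[
\D\big[r^qy(\theta r^\nu)^2\big](1)=b\,y(\theta)^2+B[y](\theta),
\]
where
\[
B[y](\theta):=c\int_0^1r^{q-1-a}\big[y(\theta r^\nu)^2-y(\theta)^2\big]\dd r
+c\int_1^\infty r^qw(1,r)\big[y(\theta)^2-y(\theta r^\nu)^2\big]\dd r
\]
and $w(1,r)=(r-1)^{-1-a}-r^{-1-a}>0$. As $y$ is non-increasing, $B[y]\ge0$.

We estimate $B[y]$ in three regions, with constants independent of $L$.
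\begin{itemize}
\item For $r<1$ we use $1+b\theta r^\nu\ge r^\nu(1+b\theta)$ and $q-2\nu=2a$. The integrand is at most $r^{a-1}(1+b\theta)^{-2}$.
\item For $1<r<2$ the bracket is at most $C(1+\theta)^{-2}\min\{1,L(r-1)\}$. This region contributes at most $CL^a(1+\theta)^{-2}$.
\item For $r>2$ the integrand is at most $Cr^{q-2-a}(1+\theta)^{-2}$.
\end{itemize}
Altogether
\[
0\le B[y](\theta)\le CL^a(1+\theta)^{-2}.
\]
The same majorants show that $B[y]$ is continuous in $\theta$, and that $y\mapsto B[y]$ is continuous from $\Y$ to $L^1(0,\infty)$.

Given $y\in\Y$, let $Y$ solve
\[
Y'=-bY_+^2-B[y],\qquad Y(0)=1 .
\]
Then $Y$ is non-increasing, $Y\le(1+b\theta)^{-1}$ and $|Y'|\le CL^a(1+\theta)^{-2}$. Since $a<1$, we can fix $L$ so large that $Y_+\in\Y$. The map $y\mapsto Y_+$ is continuous, because the monotonicity of $Y\mapsto Y_+^2$ gives $\sup|Y_1-Y_2|\le\norm{B[y_1]-B[y_2]}_{L^1}$. Schauder's theorem yields a fixed point $y=Y_+$, and the corresponding $Y$ has the stated properties.
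\end{proof}

The bounds on $Y'$ imply, uniformly in $t$,
\begin{equation}\label{vbounds}
0\le v\le u_0,\qquad \norm{v(t)^2}_q\le C,\qquad -Cs^{q-a}\le\partial_tV\le0 .
\end{equation}

\subsection{Positivity of the operator $\D$}

\begin{lemma}\label{Lem:pos}
Assume $\norm h_q<\infty$ and $|h(s)|\le Cs^{q+\nu}$. Then
\[
\int_0^\infty h\,\D h\;s^{a-1-2p}\,\dd s\ge0 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{Lem:D}(i) the integrand is bounded by $Cs^{2q-2p-1}\min\{1,s^\nu\}$, which is integrable by \eqref{pchoice}. The approximations in Lemma~\ref{Lem:D}(ii) obey the same bound, so we may assume $h\in C_c^\infty(0,\infty)$. Write $h(s)=\frac1{2\pi}\int_{\mathbb R}\hat h(\xi)s^{p+i\xi}\,\dd\xi$. Lemma~\ref{Lem:D}(iii) and Plancherel's theorem give
\[
\int_0^\infty h\,\D h\;s^{a-1-2p}\,\dd s=\frac1{2\pi}\int_{\mathbb R}\operatorname{Re}\mu(p+i\xi)\,|\hat h(\xi)|^2\,\dd\xi .
\]
It remains to show $|\arg\mu(p+i\xi)|\le\frac\pi2$, and by symmetry we may take $\xi>0$.

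Let $A(x)=\arctan(\xi/x)$ for $x>0$ and $A(0)=\frac\pi2$. Both $A$ and $|A'|$ are decreasing. From \eqref{symbol} and Euler's product for the Gamma function, an argument of $\mu(p+i\xi)$ is
\[
\vartheta=A(p)-A(p-a)-A(1-p)+\Sigma,\qquad 
\Sigma=\sum_{k\ge0}\big[A(1+a-p+k)-A(2-p+k)\big].
\]
The series is alternating with decreasing terms. Hence
\[
A(1+a-p)-A(2-p)\le\Sigma\le A(1+a-p)<\frac\pi2 ,
\]
and in particular $\vartheta<\frac\pi2$. For the lower bound we have
\begin{align*}
\frac\pi2+\vartheta&\ge\int_0^{2-p}|A'|-\int_{1-p}^{1-p+a}|A'|-\int_{p-a}^p|A'|\\
&\ge\int_0^{2-p}|A'|-\int_0^a|A'|-\int_a^{2a}|A'|\ge0 .
\end{align*}
Here we used $p-a\ge a$ and $2-p\ge2a$.
\end{proof}

\subsection{The entropy inequality}

\begin{proof}[Proof of Proposition~\ref{P.entropy}]
Take $v$ from Lemma~\ref{Lem:v} and consider $t\in[0,T]$. By \eqref{apriori} we have $\norm{u(t)^2}_q\le C$. We may therefore apply $\D$ to $\phi(t)=\phi(0)-\int_0^tu^2\,\dd\tau$ and use Fubini's theorem. This gives
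\[
\partial_tu=-\D(u^2),\qquad |\partial_tu|\le Cs^{q-a}.
\]
Together with \eqref{vbounds} and the assumption on $u(0,\cdot)$, we obtain
\begin{equation}\label{uvdiff}
|u-v|\le C_T\,s^{\rho-a}\min\{1,s^\nu\}.
\end{equation}
Thus $\zeta:=u^2-v^2$ satisfies the hypotheses of Lemma~\ref{Lem:pos} at each time. The integrand of $E$ is at most $C_Ts^{2q-\nu-2p-1}\min\{1,s^{2\nu}\}$, so $E$ is finite by \eqref{pchoice}.

The function $(u,V)\mapsto\eta(u|V_+)$ is $C^1$, with partial derivatives $u^2-v^2$ and $-2v(u-v)$. For fixed $s$ it follows that
\begin{align*}
\partial_t\eta(u|v)&=(u^2-v^2)(\partial_tu-\partial_tV)+(u-v)^2\,\partial_tV\\
&=-\zeta\,\D\zeta+(u-v)^2\,\partial_tV .
\end{align*}
By \eqref{vbounds} and \eqref{uvdiff}, both terms are bounded by $C_Ts^{2q-a}\min\{1,s^\nu\}$. We can therefore integrate against $s^{a-1-2p}\,\dd s\,\dd t$. The first term gives a non-positive contribution by Lemma~\ref{Lem:pos}, and so does the second, because $\partial_tV\le0$.
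\end{proof}

\section{A contraction for $\gamma\le\frac23$}\label{sec:contraction}

In this section $K=K_0$ and $a\le\frac13$. No comparison function is needed.

\begin{proposition}\label{P.contraction}
Let $\gamma<\rho<1-\frac a2$, and consider two solutions with
\[
\phi_1(0,s),\ \phi_2(0,s)\le Ms^\rho,\qquad |\phi_1(0,s)-\phi_2(0,s)|\le Ms\qquad\text{for all }s>0 .
\]
Then
\[
N(t):=\int_0^\infty\big(\phi_1(t,s)-\phi_2(t,s)\big)^2s^{a-3}\,\dd s
\]
is finite and non-increasing.
\end{proposition}

By \eqref{eq:phi}, the difference $\delta:=\phi_1-\phi_2$ solves
\begin{equation}\label{eq:delta}
\partial_t\delta=-\Phi\,\D\delta,\qquad \Phi:=u_1+u_2 .
\end{equation}
The coefficient $\Phi$ is concave and non-decreasing in $s$. It is thus a superposition of the functions $\min\{s,R\}$, and we treat these first.

\subsection{A weighted inequality}

\begin{lemma}\label{Lem:weighted}
Let $\norm h_\alpha<\infty$ for some $\alpha\in(\frac12,1)$. Then for all $R>0$
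\[
\int_0^\infty\min\{s,R\}\,h\,\D h\;s^{a-3}\,\dd s\ge0 .
\]
\end{lemma}

\begin{proof}
The integrand is bounded by $C\min\{s,R\}s^{2\alpha-3}$, which is integrable. By Lemma~\ref{Lem:D}(ii) and scaling we may assume $h\in C_c^\infty(0,\infty)$ and $R=1$. The integral then equals $c\int_0^1Q(\tau)\,\dd\tau$, where
\[
Q(\tau):=\frac1c\int_\tau^\infty h\,\D h\;s^{a-3}\,\dd s .
\]
Put $W(s)=h(s)/s$. Formula \eqref{kernelform} with $\alpha=1$ gives
\[
Q(\tau)=\int_\tau^\infty\!\!\int_0^\infty k(s,r)\,W(s)\big(W(s)-W(r)\big)\,\dd r\,\dd s,
\qquad
k(s,r)=\begin{cases}-s^{a-2}r^{-a},&r<s,\\ s^{a-2}\,r\,w(s,r),&r>s.\end{cases}
\]
Although $k$ changes sign, its symmetric part is non-negative. Indeed, for $r<s$ convexity gives $w(r,s)\ge(1+a)rs^{-2-a}$, and since $a\le\frac12$,
\begin{equation}\label{sym}
k(r,s)+k(s,r)\ge(1+a)r^{a-1}s^{-1-a}-r^{-a}s^{a-2}\ge0 .
\end{equation}

Let $k_\eps$ be the restriction of $k$ to $|\log(r/s)|>\eps$. This kernel is homogeneous of degree $-2$, so the substitution $r\mapsto s^2/r$ shows that
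\[
\int_0^\infty k_\eps(s,r)\,\dd r=\int_0^\infty k_\eps(r,s)\,\dd r .
\]
Both integrals converge absolutely. For $Z:=W\chi_{(\tau,\infty)}$ we deduce
\[
\iint k_\eps(s,r)Z(s)\big(Z(s)-Z(r)\big)\,\dd r\,\dd s
=\frac12\iint_{r<s}\big[k_\eps(r,s)+k_\eps(s,r)\big]\big(Z(s)-Z(r)\big)^2\,\dd r\,\dd s .
\]
By \eqref{sym} we may discard all pairs on the right except those with $r<\tau<s$. Letting $\eps\to0$, and adding the term that arises from $W-Z$, we find
\[
Q(\tau)\ge I(\tau)J(\tau)+\frac12\int_\tau^\infty W(s)^2\int_0^\tau\big[k(r,s)+k(s,r)\big]\,\dd r\,\dd s ,
\]
where
\[
I(\tau):=\int_0^\tau r^{-a}W(r)\,\dd r,\qquad J(\tau):=\int_\tau^\infty s^{a-2}W(s)\,\dd s .
\]
For $s>\tau$ and $a\le\frac13$, \eqref{sym} bounds the inner integral from below by
\[
\Big(\frac{1+a}a-\frac1{1-a}\Big)\tau^as^{-1-a}\ge2\,\tau^as^{-1-a}.
\]
On the other hand, the Cauchy--Schwarz inequality and $2-3a\ge1$ give
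\[
J(\tau)^2\le\tau^{3a-2}\int_\tau^\infty W(s)^2s^{-1-a}\,\dd s .
\]
Hence $Q\ge J\,(I+\tau^{2-2a}J)$. Differentiation shows that
\[
I+\tau^{2-2a}J=(2-2a)H,\qquad H(\tau):=\int_0^\tau r^{1-2a}J(r)\,\dd r .
\]
Since $H(\tau)=O(\tau^{2-2a})$ as $\tau\to0$, an integration by parts yields
\[
\int_0^1Q\,\dd\tau\ge(2-2a)\int_0^1\tau^{2a-1}HH'\,\dd\tau
=(1-a)\Big[H(1)^2+(1-2a)\int_0^1\tau^{2a-2}H^2\,\dd\tau\Big]\ge0 .\qedhere
\]
\end{proof}

\subsection{Improved decay of the difference}

\begin{lemma}\label{Lem:boot}
Under the assumptions of Proposition~\ref{P.contraction}, $\sup_{t\le T}\norm{\delta(t)}_\alpha<\infty$ for all $T>0$ and all $\alpha\in[\rho,1)$.
\end{lemma}

\begin{proof}
For $\alpha=\rho$ this follows from \eqref{apriori}. Suppose that it holds for some $\alpha\in[\rho,1)$. By \eqref{eq:delta} and Lemma~\ref{Lem:D}(i),
\[
|\delta(t,s)|\le Ms+C_Ts^{\alpha+\nu}\le C_Ts^{\alpha_1}\qquad\text{for }s\le2,
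\]
where $\alpha_1:=\min\{1,\alpha+\nu\}$. On the interval $[s,2s]$ we interpolate between this bound and the bound \eqref{apriori} for the $k$-th derivative. The Landau--Kolmogorov inequality gives
\[
s|\partial_s\delta(t,s)|\le C_{T,k}\,s^{(1-1/k)\alpha_1+\rho/k}\qquad\text{for }s\le1 .
\]
For $s\ge1$ the bound with exponent $\rho$ suffices. As $k$ is arbitrary, the claim holds for every exponent in $[\rho,\alpha_1)$. Finitely many such steps reach any given exponent below $1$.
\end{proof}

\subsection{Monotonicity of the distance}

\begin{proof}[Proof of Proposition~\ref{P.contraction}]
Fix $T>0$ and $\alpha\in(1-\frac a2,1)$. By Lemma~\ref{Lem:boot} we have $|\delta|\le C_T\min\{s^\alpha,s^\rho\}$. Since $2\rho<2-a<2\alpha$, the quantity $N$ is finite.

We next check that
\begin{equation}\label{absconv}
\int_0^T\!\!\int_0^\infty\Phi\,|\delta\,\D\delta|\,s^{a-3}\,\dd s\,\dd t<\infty .
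\end{equation}
For $s\le1$ the integrand is at most $C_Ts^{\rho-a+2\alpha-3}$, and the exponent exceeds $\nu-1$. For $s\ge1$ we use $|\D\delta|\le\Phi$ and $\int_0^Tu_i^2\,\dd t\le\phi_i(0,s)\le Ms^\rho$. The time integral is then at most $Cs^{2\rho+a-3}$, which is integrable on $(1,\infty)$. This proves \eqref{absconv}.

From \eqref{eq:delta} we now obtain
\[
N(t_2)-N(t_1)=-2\int_{t_1}^{t_2}\!\!\int_0^\infty\Phi\,\delta\,\D\delta\;s^{a-3}\,\dd s\,\dd t .
\]
The function $\Phi(t,\cdot)$ is concave and satisfies $0\le\Phi\le Cs^{\rho-a}$. Therefore
\[
\Phi(t,s)=\int_0^\infty\min\{s,R\}\,\big(-\partial_s^2\Phi\big)(t,R)\,\dd R ,\qquad -\partial_s^2\Phi\ge0 .
\]
By \eqref{absconv}, Fubini's theorem and Lemma~\ref{Lem:weighted}, we conclude that $N(t_2)\le N(t_1)$ for $t_1\le t_2$.
\end{proof}

\section{Passing to the limit $t\to\infty$}\label{sec:limit}

From now on $\rho$ is any exponent in the range \eqref{range}.

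\subsection{Uniqueness for the power law}

\begin{proposition}\label{P.unique}
For $K=K_0$ there is at most one solution with $\phi(0,s)=s^\rho$.
\end{proposition}

\begin{proof}
If $\rho<\frac{1+\gamma}2$, Proposition~\ref{P.entropy} applies with $E(0)=0$. Hence $u=v$, and $\phi(t)=s^\rho-\int_0^tv^2\,\dd\tau$ is determined.

Otherwise $\frac{1+\gamma}2\le\rho<1-\frac\gamma4$, which forces $\gamma<\frac23$. Then Proposition~\ref{P.contraction} applies to any two such solutions with $N(0)=0$. In both cases $\phi$ determines $f$.
\end{proof}

\subsection{Compactness}

\begin{lemma}\label{Lem:compact}
Let $f_n$ be solutions for symmetric kernels $K_n$ such that $0\le K_n\le CK_0$ and $K_n/K_0\to1$ locally uniformly on $(0,\infty)^2$. Assume that $\phi_n(0,s)\to s^\rho$ for all $s>0$, and that for some $\alpha>a$
\[
\phi_n(0,s)\le Cs^\alpha\qquad\text{for all }s\le1\text{ and all }n .
\]
Then there is a solution $f$ for $K_0$ with $\phi(0,s)=s^\rho$ such that, along a subsequence,
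\begin{equation}\label{wconv}
\int\psi(x)\,f_n(t,\dd x)\to\int\psi(x)\,f(t,\dd x)
\end{equation}
for all $t\ge0$ and all continuous $\psi$ with $|\psi(x)|\le\min\{1,x\}$.
\end{lemma}

\begin{proof}
Since $\phi_n$ is non-increasing in time, we have for all $n$, $t$ and $R\ge1$
\[
\int\min\{1,x\}\,f_n(t,\dd x)\le C,\qquad f_n(t,[R,\infty))\le CR^{-\alpha}.
\]
It follows that for $\eps\in(0,1]$
\begin{equation}\label{tight}
\int_{(0,\eps]\cup[1/\eps,\infty)}x^a\min\{1,x\}\,f_n(t,\dd x)\le C\big(\eps^a+\eps^{\alpha-a}\big).
\end{equation}
In particular $u_n(t,s)\le C\max\{1,s\}$. By \eqref{weak} the functions $\phi_n$ are locally Lipschitz on $[0,\infty)\times(0,\infty)$, uniformly in $n$. A subsequence therefore converges locally uniformly to some $\phi$ with $\phi(0,s)=s^\rho$ and $\phi(t,s)\le s^\rho$.

A pointwise limit of Bernstein functions is a Bernstein function \cite[Chapter 3]{SSV}. Hence
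\[
\phi(t,s)=c_0+c_1s+\int(1-\ee^{-sx})\,f(t,\dd x)
\]
with $c_0,c_1\geq0$ and a non-negative measure $f(t)$ on $(0,\infty)$. The bound $\phi\le s^\rho$ forces $c_0=c_1=0$.

The finite measure $(1-\ee^{-x})f_n(t,\dd x)$ has the Laplace transform $\phi_n(t,s+1)-\phi_n(t,s)$, and this converges for all $s\ge0$. The continuity theorem gives weak convergence to $(1-\ee^{-x})f(t,\dd x)$, which has no mass at $0$. This proves \eqref{wconv}.

By \eqref{wconv} and \eqref{tight} we have $u_n\to u$ pointwise. By \eqref{tight} and the assumptions on $K_n$, replacing $K_n$ with $K_0$ in \eqref{weak} causes an error that tends to zero. Dominated convergence in time shows that $f$ solves \eqref{weak} for $K_0$.
\end{proof}

\subsection{Conclusion}

In terms of $\phi$, the transformation \eqref{scaling} reads
\begin{equation}\label{scalephi}
\phi(t,s)\longmapsto TR^\gamma\phi(Tt,s/R).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T.main}]
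(i) Let $K_n=\min\{K_0,n\}$, and restrict the initial datum to $[1/n,\infty)$. This is a problem with a bounded kernel and a finite initial measure, and it has a global solution \cite{Norris}. Lemma~\ref{Lem:compact} gives a solution for $K_0$ with $\phi(0,s)=s^\rho$, and Proposition~\ref{P.unique} shows that there is no other.

The datum is invariant under \eqref{scalephi} with $R=T^\beta$. By uniqueness, so is the solution. Thus it has the form \eqref{ss}, that is,
\[
\phi(t,s)=t^{-\beta\rho}U(t^\beta s),\qquad U:=\phi(1,\cdot).
\]
Letting $t\to0$ gives $U(s)\sim s^\rho$ as $s\to0$. The tail behaviour of $g_\rho$ follows from Karamata's Tauberian theorem and the monotone density theorem \cite[Section 1.7]{BGT}.

(ii) Let $\tilde U(s)=\int(1-\ee^{-sx})\,g(\dd x)$. A dyadic decomposition and \eqref{upper} give $\tilde U(s)\le Cs^\rho$. The function $\tilde\phi(t,s)=t^{-\beta\rho}\tilde U(t^\beta s)$ is non-increasing in $t$. As $t\to0$ it therefore converges to $\Lambda s^\rho$, where
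\[
\Lambda=\lim_{z\to0}z^{-\rho}\tilde U(z)\in(0,\infty).
\]
By monotone convergence, $\tilde\phi$ is a solution on $[0,\infty)$ with datum $\Lambda s^\rho$. Applying \eqref{scalephi} with $T=1$ and $R^{\gamma-\rho}=\Lambda$ to the solution in (i) produces a solution with the same datum. The two coincide by Proposition~\ref{P.unique} and scale invariance.

(iii) We have $\phi(0,s)=s\int_0^\infty\ee^{-sx}F(x)\,\dd x$. Karamata's theorem gives
\[
\phi(0,s)\sim\Gamma(1-\rho)F(1/s)\qquad\text{as }s\to0 .
\]
Let $t_n\to\infty$ and $\sigma_n=\sigma(t_n)$. The functions $\phi_n(t,s)=t_n\sigma_n^\gamma\phi(t_nt,s/\sigma_n)$ correspond to solutions for the kernels
\[
K_n(x,y)=\sigma_n^{-\gamma}K(\sigma_nx,\sigma_ny).
\]
By \eqref{AssK} these kernels satisfy the assumptions of Lemma~\ref{Lem:compact}. Regular variation gives $\phi_n(0,s)\to s^\rho$. Potter's bounds \cite[Theorem 1.5.6]{BGT} give $\phi_n(0,s)\le Cs^\alpha$ for $s\le1$, any fixed $\alpha\in(a,\rho)$ and all large $n$.

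By Lemma~\ref{Lem:compact} and Proposition~\ref{P.unique}, a subsequence converges in the sense of \eqref{wconv} to the solution in (i). At $t=1$ the limit is $g_\rho$. Since the sequence $(t_n)$ was arbitrary, the claim follows.
\end{proof}

\begin{remark}\label{Rem:rates}
The two Lyapunov functionals also give rates. Let $K=K_0$, $\sigma=t^\beta$ and $U^t(s)=t\sigma^\gamma\phi(t,s/\sigma)$. Under the hypotheses of Proposition~\ref{P.entropy}, a change of variables gives
\[
\int_0^\infty\eta\big(\D U^t\,|\,\D U\big)\,s^{a-1-2p}\,\dd s\le E(0)\,t^{3-2\beta(p-\gamma)},
\]
and the exponent of $t$ is less than $-1$. If Proposition~\ref{P.contraction} applies to $\phi$ and the self-similar solution, then
\[
\int_0^\infty(U^t-U)^2s^{a-3}\,\dd s\le N(0)\,t^{-\beta(2-a-2\rho)} .
\]
\end{remark}

\appendix

\section{Estimates for the operator $\D$}

For $0<s<r$ let $w(s,r):=(r-s)^{-1-a}-r^{-1-a}$.

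\begin{lemma}\label{Lem:D}
Let $a<\alpha<1+a$ and $\norm h_\alpha<\infty$.
\begin{enumerate}[(i)]
\item The integral defining $\D h$ converges absolutely, and $|\D h(s)|\le C\norm h_\alpha s^{\alpha-a}$.
\item There are $h_n\in C_c^\infty(0,\infty)$ with $\norm{h_n}_\alpha\le C\norm h_\alpha$ such that $h_n\to h$ and $\D h_n\to\D h$ pointwise. Any bound $|h(s)|\le Ms^{\alpha'}$ is inherited by the $h_n$, up to a constant factor.
\item $\D s^z=\mu(z)s^{z-a}$ for $a<\operatorname{Re}z<1$ and for $z=1$, with $\mu$ as in \eqref{symbol}.
\item If $\alpha\le1$ and $h_s(r):=h(r)-h(s)(r/s)^\alpha$, then
\begin{equation}\label{kernelform}
\D h(s)=\mu(\alpha)\,s^{-a}h(s)+c\int_0^sh_s(r)\,r^{-1-a}\,\dd r-c\int_s^\infty h_s(r)\,w(s,r)\,\dd r .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have
\[
|h(s)+h(r)-h(s+r)|\le C\norm h_\alpha\begin{cases}r^\alpha+rs^{\alpha-1},&r\le s,\\ s^\alpha+sr^{\alpha-1},&r\ge s.\end{cases}
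\]
The right-hand side is integrable against $r^{-1-a}\,\dd r$, and the claim follows.

(ii) Let $\varphi_n$ be a smooth probability density supported in $[1,1+\frac1n]$. Let $\chi_n\in C_c^\infty(0,\infty)$ equal $1$ on $[\frac1n,n]$, with $0\le\chi_n\le1$ and $s|\chi_n'|\le C$. Then $h_n(s)=\chi_n(s)\int h(sr)\varphi_n(r)\,\dd r$ satisfies the stated bounds and converges pointwise to $h$. The convergence of $\D h_n$ follows from the majorant in (i).

(iii) For $0<\operatorname{Re}z<1$ we have $\int_0^\infty(1-\ee^{-sx})x^{-1-z}\,\dd x=-\Gamma(-z)s^z$. Also $\D(1-\ee^{-sx})=x^a(1-\ee^{-sx})$. If $a<\operatorname{Re}z<1$, Fubini's theorem therefore gives
\[
\D s^z=\frac{\Gamma(a-z)}{\Gamma(-z)}\,s^{z-a},
\]
which is \eqref{symbol}. For $z=1$ both sides vanish.

(iv) By (iii) it suffices to compute $\D h_s(s)$. Since $h_s(s)=0$, we have for $R>s$
\[
\int_0^R\frac{h_s(r)-h_s(s+r)}{r^{1+a}}\,\dd r
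=\int_0^s\frac{h_s(r)}{r^{1+a}}\,\dd r-\int_s^Rh_s(r)w(s,r)\,\dd r-\int_R^{R+s}\frac{h_s(r)}{(r-s)^{1+a}}\,\dd r .
\]
The last term is $O(R^{\alpha-1-a})$ and vanishes as $R\to\infty$.
\end{proof}

\end{document}
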